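\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\caA}{\mathcal A}
\newcommand{\caE}{\mathcal E}
\newcommand{\caF}{\mathcal F}
\newcommand{\caH}{\mathcal H}
\newcommand{\caI}{\mathcal I}
\newcommand{\caK}{\mathcal K}
\newcommand{\caN}{\mathcal N}
\newcommand{\caS}{\mathcal S}
\newcommand{\caT}{\mathcal T}
\newcommand{\caZ}{\mathcal Z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\ket}[1]{\vert #1\rangle}
\newcommand{\tn}[1]{\vert\!\vert\!\vert #1\vert\!\vert\!\vert}
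\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title[Exact degeneracy and gapped phases]{Exact ground state degeneracy and the classification of gapped spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bachmann and Nachtergaele conjectured that two translation invariant, finite range spin chains with a unique bulk ground state are joined by a gapped path if and only if they have the same numbers of left and right edge states. Their notion of a gap allows no splitting of the ground state energy of an open chain. We prove the conjecture in this exact form for all long chains, and we show that the degeneracies of the short chains are the only further invariants. Frustration-freeness is not assumed, and no degrees of freedom are added. Each interaction on the path has finite range. The range may grow as a frustrated end point is approached, and it stays bounded if the end points are frustration free. In particular, the $SO(2J+1)$-invariant chains lie in the phase of the product vacua with $J$ boundary particles at each edge.
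\end{abstract}

\maketitle

\section{Introduction and statement of the results}

This paper is about the classification of gapped spin chains by their edge states, proposed by Bachmann and Nachtergaele in \cite{BN}. They proved that two Product Vacua with Boundary States (PVBS) are joined by a gapped path exactly when their numbers of left and right edge states agree, and they joined the AKLT chain to one of these models. They conjectured that the same two integers classify all translation invariant, finite range chains with a unique bulk ground state \cite[Conjecture 1.1]{BN}. The gap in \cite{BN} is the distance between the two lowest distinct eigenvalues of an open chain. A gapped path must therefore keep the ground state energy \emph{exactly} degenerate, for all lengths at once. This amounts to infinitely many equations on the interaction, and it is the main difficulty addressed here.

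The earlier results on such paths concern matrix product states. Bachmann and Ogata \cite{BO} and Szehr and Wolf \cite{SW} connected the parent Hamiltonians of \cite{FNW} that have the same bond dimension. Ogata \cite{Og} proved that the edge degeneracies are a complete invariant for the non-degenerate part of her class of asymmetric frustration-free Hamiltonians. That theorem uses a weaker equivalence, in which the ground state energy may split by an amount that vanishes in the thermodynamic limit; the exact equivalence is obtained there when the bulk bond dimensions also agree. For frustrated chains, De Roeck, Fraas and Carvalho \cite{DFC} showed that every gapped ground state comes from a product state by a quasi-local evolution. Their theorem is our starting point. It does not address translation invariance or boundaries.

Each site of $\bbZ$ carries $\bbC^d$, $d\geq2$, with basis $\ket0,\dots,\ket{d-1}$. We write $\caH_n=(\bbC^d)^{\otimes n}$, $\caA_\Gamma$ for the observables in $\Gamma$, and $\tau_x$ for the translations. Collecting terms with the same convex hull does not change the Hamiltonian of any interval, so our interactions are supported on intervals. A translation invariant interaction is then a sequence of self-adjoint operators $\Phi(n)$ on $\caH_n$. It is determined by the \emph{family} $H=(H_N)_{N\geq1}$ of Hamiltonians $H_N=\sum_{I\subset[1,N]}\Phi(I)$:
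\begin{equation}\label{diff}
\Phi(n)=H_n-H_{n-1}\otimes1-1\otimes H_{n-1}+1\otimes H_{n-2}\otimes1,\qquad H_0=H_{-1}=0.
\end{equation}
Let $\fg$ be the Fr\'echet space of families for which all the norms $\|H\|_k=\sum_nn^k\|\Phi(n)\|$ are finite. Let $E_N$ be the lowest eigenvalue of $H_N$, $P_N$ its spectral projection and $d_N$ its multiplicity. As in \cite{BN}, the family is \emph{gapped} if for some $\gamma>0$ and all $N$
\begin{equation}\label{gap}
H_N-E_N\geq\gamma(1-P_N).
\end{equation}
It is \emph{frustration free} if all $\Phi(n)\geq0$ and all $E_N=0$. For an interval $\Gamma$, finite or not, $\caS^\Gamma$ is the set of ground states, that is, of states on $\caA_\Gamma$ with $\varphi(b^*[H_\Gamma,b])\geq0$ for all local $b$. The state space of the $l\times l$ matrices is $\caE_l$.

A \emph{model} is a gapped family of finite range with a unique ground state on $\bbZ$. An \emph{exact path from $N_0$ on} is a continuously differentiable map $[0,1]\to\fg$ such that every $H(s)$ has finite range and \eqref{gap} holds with one $\gamma>0$ for all $s$ and all $N\geq N_0$.

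\begin{thm}[Exact classification]\label{main}
For every model there are integers $l,r\geq1$ such that $\caS^{[1,\infty)}\cong\caE_l$, $\caS^{(-\infty,0]}\cong\caE_r$, and $d_N=lr$ for large $N$. For two models $H^0,H^1$ with the same $d$, the following are equivalent:
\begin{enumerate}
\item $l_0=l_1$ and $r_0=r_1$;
\item $H^0$ and $H^1$ are joined by an exact path from some $N_0$ on;
\item for $\Gamma=\bbZ$, $(-\infty,0]$ and $[1,\infty)$, a quasi-local automorphism maps $\caS_0^\Gamma$ onto $\caS_1^\Gamma$.
\end{enumerate}
For a prescribed $N_0\geq1$, such a path exists if and only if \textup{(i)} holds and $d^0_N=d^1_N$ for all $N\geq N_0$. It can be chosen with range bounded on compact subsets of $(0,1)$.
\end{thm}

The condition on short chains cannot be dropped. Let $n_x$ be the projection onto the orthogonal complement of $\ket0$ at $x$. The families $\sum_{x\leq N}n_x$ and $\sum_{x<N}(n_x+n_{x+1})$ both have $l=r=1$, but $d_1$ is $1$ for the first and $d$ for the second. Apart from this correction, Theorem~\ref{main} is the conjecture of \cite{BN} for gapped end points. It also shows that the form of the edge state spaces, which is a hypothesis there, is automatic.

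\begin{thm}[Bounded range]\label{bounded}
If each of $H^0,H^1$ is frustration free or has $l=r=1$, the path in Theorem~\ref{main} can be chosen with range bounded on $[0,1]$.
\end{thm}

The next statement is proved in \cite{BN} for $J=1$, and left there as an expectation for larger $J$.

\begin{cor}\label{SO}
For every $J\geq1$, the $SO(2J+1)$-invariant chain of \cite{TZX} is joined to the PVBS models with $n_L=n_R=J$ by a path of bounded range that is exact from $N_0=1$ on.
\end{cor}

Two limitations should be stated. The conjecture asks that each interaction on the path have finite range, and does not mention a common bound. For a frustrated end point with $lr>1$, we do not know whether the range can be kept bounded near that end point; what we prove there is continuous differentiability in every norm $\|\cdot\|_k$. Moreover, unlike the paths of \cite{BN,BO,Og}, ours need not consist of positive interactions.

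Section~\ref{sec:prelim} collects locality estimates. In Sections~\ref{sec:bulk} and~\ref{sec:edge} we bring the ground state spaces of a model to a normal form by a translation invariant evolution. Truncating this evolution would split the degeneracy. In Section~\ref{sec:exact} we instead approximate its action on the ground states by evolutions with commuting terms, which preserve both the spectrum and the finiteness of the range, and we prove Theorem~\ref{main}. In Section~\ref{sec:bounded} we decouple the edge states of a frustration-free model by moving inside a real algebraic set of boundary conditions.

\section{Flows and a gap estimate}\label{sec:prelim}

\subsection{Flows}
We write $X(n)$ for the $n$-neighborhood of $X$, and $O(n^{-\infty})$ for decay faster than every power. On a chain with arbitrary finite local dimensions, let $\tn G_k=\sup_x\sum_{I\ni x}|I|^k\|G_I\|$ for an interaction $G$. For an operator we take the infimum over its decompositions.

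\begin{lemma}\label{LR}
For every $k$ there are $k'$ and $C$ with the following property. Let $\beta_t$ be the evolution generated by a time dependent interaction $G$, let $\beta^Y_t$ be generated by its terms inside $Y$, and put $\mu=1+|t|\sup\tn G_{k'}$. If $X$ is an interval, $b\in\caA_X$ and $Y\supset X(n)$, then
\[
\|\beta_t(b)-\beta^Y_t(b)\|\leq C\min\{e^{C\mu},\,|X|\mu^{k'}\}\,n^{-k}\|b\|.
\]
\end{lemma}
\begin{proof}
The first bound is the Lieb--Robinson bound \cite[Section 3]{NSY}, summed over the sites on the two sides of $X(n)$. For the second we split the interaction by range, as in \cite{MKN}. After rescaling time, $\tn G_{k'}\leq1$. The claim is trivial for $|t|\geq c\sqrt n$. Otherwise we compare both evolutions, by Duhamel's formula, with the one generated by the terms of length at most $\sqrt n$ inside $X(n)$. The longer terms contribute $O(|t|(|X|+n)n^{-k'/2})$. The short terms that cross the boundary of $X(n)$ contribute $O(|X|e^{-c'\sqrt n})$ if $c$ is small, by the Lieb--Robinson bound for finite range.
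\end{proof}

For continuous $G:[0,1]\to\fg$, let $U_N'(t)=iG_N(t)U_N(t)$ and $U_N(0)=1$. Then for $A\in\fg$
\begin{equation}\label{poly}
\|U(t)AU(t)^*\|_k+\|U(t)^*AU(t)\|_k\leq C_k\bigl(1+\sup\|G\|_{k'}\bigr)^{k'}\|A\|_{k'},
\end{equation}
with $k'$ depending only on $k$. Indeed, insert the evolved terms of $A$ in \eqref{diff}. A term of length less than $n/3$ is at distance at least $n/3$ from one end of $[1,n]$, so its four contributions cancel in pairs up to the error in Lemma~\ref{LR}. The longer terms are small. The bracket $i[\cdot,\cdot]$ is continuous on $\fg$, and by Duhamel's formula conjugation depends smoothly on parameters in $G$. See \cite{KS} for this framework in infinite volume.

We call $U=U(1)$ a \emph{flow} if $G$ is smooth and vanishes near $0$ and $1$; the last condition can always be arranged by a change of time. Flows form a group. On $\bbZ$ and on the half-lines, $\Ad U^*=U^*(\cdot)U$ converges to a quasi-local automorphism, which intertwines the dynamics of $H$ and of $U^*HU$.

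We use the spectral flow of \cite{HW,BMNS}. Let $f$ be a real, even Schwartz function of integral $1$ whose Fourier transform is supported in $(-\gamma,\gamma)$, and set
\[
\caF_H(A)=\int f(t)\,e^{itH}Ae^{-itH}dt,\qquad \caI_H(A)=\int f(t)\int_0^te^{iuH}Ae^{-iuH}du\,dt.
\]
These maps are quasi-local by Lemma~\ref{LR} and preserve $\fg$ by \eqref{poly}. Given a path $H(s)$, let $S'=i\caI_H(H')S$ and $S(0)=1$. Since $i[H,\caI_H(A)]=\caF_H(A)-A$,
\begin{equation}\label{sflow}
(S^*HS)'=S^*\caF_H(H')S.
\end{equation}
If the gap is at least $\gamma$, every $\caF_H(A)$ commutes with the ground state projection $P$, and hence $P(s)=S(s)P(0)S(s)^*$.

\subsection{The standard family}
By \eqref{diff}, boundary conditions are part of the formalism. For self-adjoint $b$ on $\caH_j$, consider the family that equals $b\otimes1$ for $N\geq j$ and vanishes for $N<j$, its mirror image, and the family that equals $b$ for $N=j$ and vanishes otherwise. We call these \emph{boundary families}. They have finite range, their $k$-norms are at most $4(j+2)^k\|b\|$, and they do not affect the dynamics on $\bbZ$. Padding the terms of an interaction with $j$ identities on each side gives the family $N\mapsto1\otimes H_{N-2j}\otimes1$.

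Let $\omega_0$ be the product state of $\ket0$, the \emph{vacuum}, and let $\Pi^0_X$ be the projection onto the vacuum in $X$. Taking the vacuum expectation outside $X$ defines a conditional expectation $\bbE_X$.

Given $l$ and $r$, fix the least $a\geq1$ with $d^a\geq\max\{l,r\}$, and projections $Q_L,Q_R$ on $\caH_a$ of ranks $l,r$ whose ranges contain the vacuum. For $N>2a$, divide $[1,N]$ into \emph{cells}: the two end blocks of $a$ sites and the single sites between them. To the cells we attach the projections $Q_L,\Pi^0_x,\dots,Q_R$. For an interval $J$ made of cells, let $\Pi_J$ be the product of their projections, and put $\Pi_N=\Pi_{[1,N]}$. The \emph{standard family} is $\caN_N=\sum_{\text{cells }x}(1-\Pi_x)$, with $\caN_N=0$ for $N\leq2a$. It has finite range, ground state projection $\Pi_N$ and gap $1$.

Any family decomposes as $A_N=\sum_JA(J)$ over intervals of cells, where
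\[
A(J)=A_J-A_{J'}-A_{J''}+A_{J'\cap J''}
\]
and $J',J''$ arise by deleting the first or the last cell. The term $A(J)$ depends only on $|J|$ and on which end cells $J$ contains. Conversely, terms of this kind define a family, which lies in $\fg$ if they are $O(|J|^{-\infty})$, with corresponding bounds on the norms. Since $Q_L$ and $Q_R$ dominate the vacuum projection,
\begin{equation}\label{cells}
\|A(J)\Pi_J\|\leq4\max_{2a<n\leq|J|}\|A_n\Pi_n\|\qquad\text{if $A_n=0$ for $n\leq2a$.}
\end{equation}
Finally, $1-\Pi_J\leq\sum_{x\subset J}(1-\Pi_x)$ gives for self-adjoint $Z_J\in\caA_J$
\begin{equation}\label{rel}
\pm\sum_JZ_J\leq\Bigl(\sup_x\sum_{J\supset x}\|Z_J\|\Bigr)\caN\qquad\text{if all $Z_J\Pi_J=0$.}
\end{equation}

\subsection{A gap estimate}
The next lemma follows the method of \cite{BH,DS}. We need its linear dependence on $s$. It concerns a finite chain with arbitrary local dimensions and a product vacuum, with projection $\Pi^0$ and $\caN=\sum_x(1-\Pi^0_x)$.

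\begin{lemma}\label{stab}
There is $k$ such that for all $M,\gamma>0$ there is $\delta>0$ with the following property. Suppose that $0<s\leq1$, $K\Pi^0=0$, $K\geq\gamma(1-\Pi^0)+s\caN$, $\tn K_k\leq M$ and $\tn V_k\leq\delta s$. Then $K+V$ has a unique ground state and a gap at least $\gamma$.
\end{lemma}
\begin{proof}
Suppose that the two lowest eigenvalues of $K+tV$, counted with multiplicity, differ by at least $\gamma/2$ for $t\leq t_1$. Use the spectral flow for $\gamma/2$. By \eqref{sflow}, $S^*(K+t_1V)S=K+\sum_IZ^I$, where $Z^I=\int_0^{t_1}S^*\caF(V_I)S\,dt$ commutes with $\Pi^0$. By Lemma~\ref{LR}, $Z^I$ is within $C|I|\,\|V_I\|n^{-3}$ of $\caA_{I(n)}$ if $k$ is large. Each $\bbE_J(Z^I)$ commutes with $\Pi^0_J$. Expand $Z^I$ in the telescopic sum of the $\bbE_{I(n)}(Z^I)$ and subtract vacuum expectations. This writes $\sum_IZ^I$ as a constant plus a sum as in \eqref{rel}, bounded by $C\delta s\caN$. If $C\delta\leq1$, the gap at $t_1$ is therefore at least $\gamma$. By continuity, this holds up to $t_1=1$.
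\end{proof}

\section{The ground state in the bulk}\label{sec:bulk}

A ground state is called gapped if $0$ is a simple, isolated eigenvalue of its GNS Hamiltonian. We use \cite[Theorem 2.1]{DFC}: \emph{a gapped ground state $\omega$ of a uniformly bounded, finite range interaction on $\bbZ$ is the composition of a pure product state with the time-one evolution of a time dependent, exponentially decaying interaction.} After on-site rotations, we have $\omega=\omega_0\circ\alpha$ with such an evolution $\alpha$. It need not commute with translations.

\begin{prop}\label{bulk}
If $\omega$ is translation invariant, then $\omega=\omega_0\circ\Ad U^*$ for a flow $U$.
\end{prop}

We first reach $\omega$ approximately. The idea is to cut the chain in a translation invariant superposition of places, and to record each cut by a word that rarely occurs by accident. Such words play the role of the markers of symbolic dynamics \cite{Kr}.

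\begin{lemma}\label{marker}
For large $m$ and $L=3m^{14}$, there is a flow $U$ such that $\beta=\Ad U^*$ satisfies:
\begin{enumerate}
\item for intervals $X$, $b\in\caA_X$ and $n\geq L$, the operators $\beta^{\pm1}(b)$ are within $O(n^{-\infty})\|b\|$ of $\caA_{X(n)}$, uniformly in $m$ and $X$;
\item the restriction of $\omega_0\circ\beta-\omega$ to $[-4L,4L]$ tends to zero in norm as $m\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
We write $\approx$ for equality up to $O(m^{-\infty})$ in norm.

\emph{Part i: Cuts.} Removing from the generator of $\alpha$ the terms that cross the bond $(0,1)$ changes $\alpha$ by an inner automorphism. Its unitary is approximated on $[1-m,m]$ up to $O(m^{-\infty})$. So there is a unitary $c_0\in\caA_{[1-m,m]}$ such that $\omega(c_0^*\cdot c_0)\approx\omega_-\otimes\omega_+$, where $\omega_\pm$ are pure states of the half-lines, independent of $m$, and $\omega$ is normal with respect to $\omega_-\otimes\omega_+$. Let $(\caK,\xi)$ be the GNS space and vector of $\omega_+$. On $[m+1,\infty)$ we have $\omega_+\approx\omega$.

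By translation invariance, the restriction of $\omega$ to $[1,\infty)$ is normal both on $\caK$ and on $\bbC^d\otimes\caK$, where the second factor carries the shifted representation. These two irreducible representations are therefore equivalent. We fix one equivalence and iterate it to identify $\caK$ with $\caH_n\otimes\caK$.

Let $c_n=\tau_n(c_0)$ and $n\geq2m$. Since $c_0$ and $c_n$ have disjoint supports, the state of $c_n\xi$ on $[n+1,\infty)$ is $\approx\omega(c_n^*\cdot c_n)$, hence $\approx$ the translate of the pure state $\omega_+$. It follows that $c_n\xi\approx\phi_n\otimes\xi$ for a unit vector $\phi_n\in\caH_n$, uniformly in $n$.

\emph{Part ii: Markers.} Consider the $d^{m-2}$ words $w=0^m1v1$ of length $2m$. No proper prefix of $w$ is a suffix, so two occurrences of $w$ cannot overlap. Let $p_x$ be the projection onto $w$ at $[x+1,x+2m]$. By averaging over $v$, we can choose $w$ such that $p_x\xi\approx0$ for $0\leq x\leq31L$, and $p_x\phi_n\approx0$ for all $n\leq31L$ and all positions inside $[1,n]$. Let $\hat\phi_n\approx\phi_n$ be the normalized projection of $\phi_n$ onto the words that do not contain $w$.

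Let $u_0=qc_{2m}c_0$, where $q$ is a unitary on $[1,2m]$ with $q\phi_{2m}=\ket w$, and let $u_x=\tau_x(u_0)$. Then $u_x\xi\approx\phi_x\otimes w\otimes\xi$ for $x\geq2m$. A \emph{configuration} is a subset $\eta=\{x_1<\dots<x_p\}$ of $X=[L,30L]$ with spacings at least $4m$. The corresponding $u_x$ have disjoint supports, and applying them from left to right gives
\[
\prod_{x\in\eta}u_x\,\xi\approx\Xi_\eta:=\hat\phi_{x_1}\otimes w\otimes\hat\phi_{x_2-x_1-2m}\otimes w\otimes\dots\otimes w\otimes\hat\xi .
\]
Here $\hat\xi$ is the normalized projection of $\xi$ onto the absence of $w$ at the remaining positions up to $31L$. Thus $p_y\Xi_\eta=1_\eta(y)\Xi_\eta$ for $0\leq y\leq31L$, and $W\ket\eta=\Xi_\eta$ defines an isometry. Set
\[
T_x=p_xu_x\prod_{|y-x|<4m}(1-p_y)-\text{adjoint}.
\]
On a chain of qubits, let $t_x$ be $\sigma_x^+-\sigma_x^-$ times the projection onto the absence of other particles at distance less than $4m$. For $x\in X$ and every configuration, $T_xW\ket\eta\approx Wt_x\ket\eta$. The difference is a joint eigenvector of the $p_y$ with $y\leq31L$ and $|y-x|>6m$, with eigenvalues $1_\eta(y)$. Only polynomially many configurations in $m$ share these eigenvalues, so $T_xW\approx Wt_x$ in operator norm. With $z=m^{-3}$, Duhamel's formula gives
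\begin{equation}\label{super}
e^{z\sum_{x\in X}T_x}\xi\approx\sum_\eta\chi_\eta\Xi_\eta,\qquad\chi=e^{z\sum_{x\in X}t_x}\ket\emptyset.
\end{equation}
Define $T^0_x$ in the same way from the unitary that exchanges the words $0^{2m}$ and $w$. Then \eqref{super} holds for the vacuum, with the \emph{same} $\chi$, and with the basis vectors $\Xi^0_\eta$ that have $w$ at $\eta$ and $0$ elsewhere.

By Taylor's formula, the probability of $x\in\eta$ in the state $\chi$ is $z^2+O(m^2z^3)\geq z^2/2$. By the Lieb--Robinson bound, the covariances are at most $Ce^{-|x-y|/Cm}$. Let $D=m^{14}$. By Chebyshev's inequality, a given interval of length $D$ in $X$ misses $\eta$ with probability $O(m/Dz^4)=O(1/m)$. Hence, up to an error $o(1)$, we may keep only the configurations that meet each of the $87$ consecutive intervals of length $D$ in $X$.

\emph{Part iii: Filling the segments.} For $2m\leq n\leq2D$, choose a self-adjoint $g_n$, supported on the span of the words of length $n$ without $w$, such that $e^{ig_n}\ket{0^n}=\hat\phi_n$. The translates of the operators $p_0\otimes g_n\otimes p_{n+2m}$ all commute: two distinct ones overlap in at most a common marker, or else their product is zero. Let $V$ be the time-one evolution generated by their sum. It enlarges supports by at most $2D+4m$. For the configurations that we kept, $V\Xi_\eta^0$ and $\Xi_\eta$ have the same tensor factor from the first to the last marker. For $b\in\caA_{[5L,25L]}$ we obtain
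\[
\langle\Xi_\eta,b\,\Xi_{\eta'}\rangle=\langle V\Xi^0_\eta,b\,V\Xi^0_{\eta'}\rangle .
\]
Indeed, both sides vanish unless $\eta$ and $\eta'$ have the same first and last markers, and then the outer factors drop out.

Let $T=\sum_xT_x$, $T^0=\sum_xT_x^0$ and $U=e^{-zT}Ve^{zT^0}$. The evolutions $e^{\pm zT}$ and $e^{\pm zT^0}$ have tails $O(m^Ce^{-n/Cm})$, which proves (i). We have also shown that $\omega$ evolved by $e^{zT}$ and $\omega_0$ evolved by $Ve^{zT^0}$ agree on $[5L,25L]$ up to $o(1)$. Applying $e^{-zT}$ and translating gives (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{bulk}]
Let $\beta_0=\alpha$ and $\beta_1=\beta$; both satisfy (i) and (ii) of the lemma. Define
\[
k^i=\beta_i^{-1}\bigl(1-\Pi^0_{[-3L,3L]}\bigr),\qquad k^s=(1-s)k^0+sk^1,\qquad\kappa^s_x=\alpha(\tau_x(k^s)).
\]
By (i) and (ii), $\omega_0(\kappa_x^s)=\omega(k^s)=o(1)$. Divide $\bbZ$ into blocks $B$ of length $L$, regard them as sites, and let $n_B=1-\Pi^0_B$. For $x\in B$, the operator $\beta_i\tau_{-x}\alpha^{-1}(n_B)$ is within $o(1)$ of $\caA_{[-3L,3L]}$. Its vacuum expectation is $o(1)$, by (ii) and the translation invariance of $\omega$. So its compression by $\Pi^0_{[-3L,3L]}$ is $o(1)$. This says that $\|n_B(1-\kappa_x^i)\|\leq\delta=o(1)$, and hence $n_B\leq2\kappa^i_x+2\delta^2$. Therefore
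\[
\lambda_B=\frac1L\sum_{x\in B}\kappa_x^s-\frac12n_B+\delta^2\geq0,\qquad\omega_0(\lambda_B)=o(1).
\]
Let $J=B(5L)$ and $\lambda_B^0=(1-\Pi_J^0)\bbE_J(\lambda_B)(1-\Pi_J^0)\geq0$. Positivity gives $\|\bbE_J(\lambda_B)\Pi^0_J\|=o(1)$. With (i), it follows that $\sum_B(\lambda_B-\lambda_B^0)$ is $o(1)$ in every norm $\tn\cdot_k$ of the blocked chain. For a finite interval $\Lambda$ made of blocks,
\[
H_\Lambda(s):=\frac1L\sum_{x\in\Lambda}\bbE_\Lambda(\kappa^s_x)=\Bigl(\frac12\caN+\sum_{B\subset\Lambda}\bbE_\Lambda(\lambda_B^0)\Bigr)+\sum_{B\subset\Lambda}\bbE_\Lambda(\lambda_B-\lambda_B^0)+\text{const}.
\]
We now fix $m$ so large that Lemma~\ref{stab} applies. Then $H_\Lambda(s)$ has a unique ground state and a gap at least $1/4$, for all $s$ and $\Lambda$. At $s=0$ this state is the vacuum, because $H_\Lambda(0)\geq0$ has zero vacuum expectation.

Let $K(s)\in\fg$ have the density $k^s/L$. The interactions of $H_\Lambda(s)$ converge termwise, with uniform bounds, to one whose dynamics is that of $K(s)$ conjugated by $\alpha$. By Lemma~\ref{LR}, their spectral flows converge to $\alpha\circ\Ad S^*\circ\alpha^{-1}$, where $S$ is the flow generated by $\caI_{K(s)}(K'(s))$. So the ground states of $H_\Lambda(1)$ converge to $\sigma\circ\alpha^{-1}$, where $\sigma=\omega\circ\Ad S^*$ is translation invariant.

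The state $\omega_0\circ\beta\circ\alpha^{-1}$ vanishes on every $\kappa_x^1$. Using it as a trial state bounds the ground state energy of $H_\Lambda(1)$ uniformly in $\Lambda$. Hence $\sum_x\sigma(\tau_x(k^1))<\infty$, and translation invariance forces $\sigma(k^1)=0$. Thus $\sigma=\omega_0\circ\beta$, and $\omega$ is obtained from $\omega_0$ by a flow.
\end{proof}

\section{Boundary states}\label{sec:edge}

\begin{prop}[Normal form]\label{normal}
For every model there are $l,r$ and a flow $U$ such that $P_N=U_N\Pi_NU_N^*$ for all large $N$. The half-line ground states of $U^*HU$ are the states supported on $Q_L$, respectively $Q_R$, tensored with the vacuum. In particular, every ground state on a half-line is a limit of ground states of finite chains.
\end{prop}

We begin with a standard observation. Let $g$ have a smooth Fourier transform, compactly supported in the frequencies $(0,\gamma)$. By \eqref{gap}, the operators $\int g(t)e^{itH_N}be^{-itH_N}dt$ annihilate $\Ran P_N$. So the GNS Hamiltonian of any limit of finite volume ground states has no spectrum in $(0,\gamma)$. Ground states form a face of the state space \cite[Theorem 5.3.37]{BR}, and every unit vector in the kernel of a GNS Hamiltonian is a ground state. The unique bulk ground state of a model is therefore pure, gapped and translation invariant.

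By Proposition~\ref{bulk}, we may conjugate $H$ by a flow and assume that this state is $\omega_0$. For the rest of the section, $H\in\fg$ is a gapped family with this property. It need not have finite range.

\begin{lemma}\label{paste}
There are $\varepsilon_m\to0$ such that $\varphi(\Pi^0_J)\geq1-\varepsilon_m$ for every interval $\Gamma$, every $\varphi\in\caS^\Gamma$ and every finite interval $J$ whose $m$-neighborhood in $\bbZ$ lies in $\Gamma$.
\end{lemma}
\begin{proof}
For $J$ of bounded length, this follows from weak-$*$ compactness and the uniqueness of the bulk ground state. In general, let $\varphi'$ be the state on $\bbZ$ that is $\varphi$ on $J$ and the vacuum outside. Let $\varphi''$ be the state on $\Gamma$ that is the vacuum on $J$ and $\varphi$ outside. The latter comes from $\varphi$ by a channel with Kraus operators in $\caA_J$. The ground state inequality for these operators, and the gap of $\omega_0$, give
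\[
\sum_{I\subset\Gamma}(\varphi''-\varphi)(\Phi(I))\geq0,\qquad\sum_{I\subset\bbZ}(\varphi'-\omega_0)(\Phi(I))\geq\gamma\bigl(1-\varphi(\Pi^0_J)\bigr).
\]
Add the two inequalities. The terms inside $J$ cancel, and those disjoint from $J$ vanish. The remaining terms cross an end of $J$. Those of length greater than $n$ contribute $O(1/n)$. On the others all four states are close to the vacuum if $m$ is large, by the first case. Let $m\to\infty$ and then $n\to\infty$.
\end{proof}

\begin{rem}\label{FFunique}
For a gapped, frustration-free family of finite range, it is enough to know that the zero energy state $\omega$ on $\bbZ$ is unique. That state is then pure and gapped as above, and Proposition~\ref{bulk} applies. A ground state $\varphi$ on $\bbZ$ cannot lose energy when an interval is replaced by $\omega$, so $\sum_I\varphi(\Phi(I))<\infty$. Hence $\varphi\circ\tau_x\to\omega$ as $x\to\pm\infty$. After conjugation by the flow, the preceding proof gives $\varphi(\Pi^0_{[-x,x]})\to1$. So $\varphi=\omega$, and the family is a model.
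\end{rem}

\begin{proof}[Proof of Proposition~\ref{normal}]
\emph{Part i: The half-lines.} By Lemma~\ref{paste}, every ground state on $[1,\infty)$ is a norm limit of states that are the vacuum outside a finite set. It is therefore normal in the irreducible vacuum representation, whose cyclic vector we call $\Omega$. Since pure ground states exist, the dynamics is implemented there by an operator $H_+\geq0$, and the ground states are the density matrices on its kernel. Let $P_+$ be the projection onto this kernel. The lemma gives $\|(1-\Pi^0_{(m,\infty)})P_+\|\to0$, and $\Pi^0_{(m,\infty)}$ has finite rank. So $P_+$ has finite rank $l$. By the observation above, $H_+$ has no spectrum in $(0,\gamma)$.

Every vector of the kernel has the form $P_+b\Omega=\int f(t)e^{itH_+}b\Omega\,dt$ with $b$ local. By Lemma~\ref{LR}, $e^{-itH_+}n_xe^{itH_+}$ is within $C(1+|t|)^{k'}x^{-k}$ of an operator supported in $[x/2,3x/2]$. That operator is equally close to the bulk evolution of $n_x$, which annihilates the vacuum. Hence $\|n_xP_+\|=O(x^{-\infty})$, and $\|(1-\Pi^0_{(n,\infty)})P_+\|=O(n^{-\infty})$.

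We remove these tails by an infinite product of unitaries, as in \cite{KSY}. For large $n$, the space $\Pi^0_{(n,\infty)}\Ran P_+$ is the range of a rank $l$ projection $Q_n$ on $\caH_n$, tensored with the vacuum. There are self-adjoint $g_n$ on $\caH_n$, with $\|g_n\|=O(n^{-\infty})$, such that $e^{ig_n}$ conjugates $Q_{n-1}\otimes\Pi^0_n$ to $Q_n$. One more local unitary conjugates $Q_L\otimes\Pi^0$ to the first $Q_n$. Let the corresponding boundary families act one after the other, on time intervals of length proportional to $n^{-2}$. This is a flow. It acts trivially on $\bbZ$ and on $(-\infty,0]$, and on $[1,\infty)$ it conjugates $Q_L\otimes\Pi^0$ to $P_+$.

The same construction on $(-\infty,0]$ defines $r$. After conjugating $H$ by both flows, its half-line ground states are those described in the proposition.

\emph{Part ii: Finite chains.} Weak-$*$ limits of finite volume ground states at either end are half-line ground states. Lemma~\ref{paste} controls the sites in $[m+1,N-m]$. Letting $N\to\infty$ and then $m\to\infty$, we obtain
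\begin{equation}\label{qual}
\|(1-\Pi_N)P_N\|\to0.
\end{equation}
On $[1,N-a]$, a state in $\Ran\Pi_N$ coincides with a ground state of $[1,\infty)$, which is stationary. Hence
\begin{equation}\label{stat}
\|\Pi_N[H_N,b]\Pi_N\|=O(N^{-\infty})\|b\|
\end{equation}
for $b$ supported in $[1,3N/4]$. The same holds for $b$ supported in $[N/4,N]$.

Let $x$ be a cell in the left half, $q=1-\Pi_x$, and let $h$ be the sum of the terms of $H_N$ inside $[1,3N/4]$. Then $qH_N\Pi_N=qh\Pi_N+O(N^{-\infty})$. For $b=hq$, the operator in \eqref{stat} is $-(qh\Pi_N)^*qH_N\Pi_N$. So $qH_N\Pi_N=O(N^{-\infty})$. Arguing likewise on the right and summing over cells, we get $(1-\Pi_N)H_N\Pi_N=O(N^{-\infty})$.

Next apply \eqref{stat} to the unitaries of $\Ran Q_L$ and $\Ran Q_R$, and average over them. This shows that $\Pi_NH_N\Pi_N$ is a scalar $e_N$ on $\Ran\Pi_N$, up to $O(N^{-\infty})$. Thus $(H_N-e_N)\Pi_N=O(N^{-\infty})$. Pairing this with a ground state and using \eqref{qual} gives $E_N-e_N=O(N^{-\infty})$. The gap then gives $(1-P_N)\Pi_N=O(N^{-\infty})$.

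Together with \eqref{qual}, this shows that $P_N$ has rank $lr$ and $\|P_N-\Pi_N\|=O(N^{-\infty})$ for large $N$. So $P_N=e^{iG_N}\Pi_Ne^{-iG_N}$ with $\|G_N\|=O(N^{-\infty})$. By \eqref{diff}, $(G_N)$ belongs to $\fg$. Its flow acts trivially on all infinite chains, and it completes the construction.
\end{proof}

\section{A path of exactly degenerate Hamiltonians}\label{sec:exact}

\begin{prop}\label{exact}
Every model is joined to the standard family with the same $l,r$ by an exact path from some $N_1$ on. The range is bounded outside any neighborhood of the initial point.
\end{prop}

We call a family \emph{commuting} if it is a boundary family, or if it is the padded sum of the translates of a local operator that commutes with all its translates. If $C$ is commuting and $A$ has finite range, then $e^{itC}Ae^{-itC}$ has finite range, bounded independently of $t$. Indeed, each evolved term stays in a bounded neighborhood of its support, and depends only on those ends of the chain that are at a bounded distance. Let $\fs$ be the real span of the commuting families.

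Approximations of one-dimensional evolutions by circuits are well known, see \cite{RWW}. Here the circuits must be translation invariant, and they must converge along a continuously differentiable curve. It suffices, however, to approximate the action on the ground states.

\subsection{Commuting generators}

\begin{lemma}\label{context}
Let $U(t)$ be a flow with generator $G(t)$. For every large integer $R$ there are smooth curves $G_R(t)$ in a finite dimensional subspace of $\fs$ and $Z_R(t)$ in $\fg$, vanishing near $t=0,1$, such that
\[
\bigl(G(t)-G_R(t)-Z_R(t)\bigr)_N\,U_N(t)\Pi_N=0\qquad(N>2a).
\]
For every $k$, uniformly in $t$, $\|G_R\|_k$ is polynomially bounded in $R$ and $\|Z_R\|_k=O(R^{-\infty})$.
\end{lemma}
\begin{proof}
Fix two mutually unbiased bases of $\bbC^d$. A projection onto a vector of the first and one onto a vector of the second have a sum of norm $1+d^{-1/2}<1.8$. So in at least one basis, every letter has probability less than $0.9$ in the bulk state $\omega_0\circ\Ad U(t)^*$. Choose a smooth partition of unity $\theta_1(t)+\theta_2(t)=1$ such that basis $i$ has this property on the support of $\theta_i$.

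Let $I$ be an interval of length $n\leq R/4$. A \emph{context} is a word in one of the bases on the $R$ sites to the left and the $R$ sites to the right of $I$. It is \emph{good} if, for every $1\leq j<R+n$, two of its sites at distance $j$ carry different letters. If $p$ projects onto a good context and $g\in\caA_I$, then $g\otimes p$ commutes with all its translates. For shifts $j<R+n$ the products vanish, and for larger shifts the supports overlap only in the contexts.

Let $\Gamma^i_I$ project onto the good contexts in basis $i$. We claim that if $\theta_i(t)>0$ and $I$ is at distance at least $2R$ from the ends, then
\begin{equation}\label{bad}
\|(1-\Gamma_I^i)U_N(t)\Pi_N\|=O(R^{-\infty}).
\end{equation}
Consider the contexts that fail for a given $j$. There is an interval of at least $R/4$ sites $x$ such that $x$ and $x+j$ both belong to the context: use the left part if $j\leq R/2$, and both parts otherwise. If $j<R^{1/3}$, the left part is $j$-periodic, and we replace $j$ by a multiple in $[R^{1/3},2R^{1/3}]$. We can then choose greedily $\lfloor R^{1/3}\rfloor$ pairs $\{x,x+j\}$ whose sites are all mutually at distance at least $R^{1/3}$. The two letters of each pair must agree. By Lemma~\ref{LR}, in any state in $\Ran U_N(t)\Pi_N$ these letters are independent and have the bulk distribution, up to $O(R^{-\infty})$. So the probability is at most $0.9^{\lfloor R^{1/3}\rfloor}+O(R^{-\infty})$. Summing over $j$ proves \eqref{bad}.

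Define $G_R$ from $G$ by deleting the terms of length greater than $R/4$, and by multiplying each remaining term at distance at least $2R$ from the ends by $\theta_1\Gamma^1_I+\theta_2\Gamma^2_I$. The unmodified terms form a combination of boundary families. Thus $G_R(t)\in\fs$, with range $O(R)$ and polynomially bounded norms.

Let $A=U(t)^*(G-G_R)U(t)$, redefined to be zero for $N\leq2a$. By \eqref{bad} and \eqref{poly}, $\|A_N\Pi_N\|\leq N\,O(R^{-\infty})$, and each $\|A\|_k$ is polynomially bounded in $R$. Let $B$ be the family with the terms
\[
B(J)=A(J)-(1-\Pi_J)A(J)(1-\Pi_J).
\]
Then $(A-B)_N\Pi_N=0$. By \eqref{cells}, $\|B(J)\|\leq|J|\,O(R^{-\infty})$, and also $\|B(J)\|\leq C_kR^{k'}|J|^{-k}$ for every $k$. Use the first bound for $|J|\leq R^p$ and the second otherwise, with $p$ arbitrarily large. This gives $\|B\|_k=O(R^{-\infty})$. We set $Z_R=U(t)BU(t)^*$.
\end{proof}

\subsection{The path}

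\begin{proof}[Proof of Proposition~\ref{exact}]
Let $U$ be the flow of Proposition~\ref{normal}, valid for $N\geq N_1>2a$.

\emph{Part i: Generators in $\fs$.} Extend $G_R$ and $Z_R$ to a real parameter $\rho\geq R_0$ by convex combinations of consecutive values, using a fixed smooth step function. The conclusions of Lemma~\ref{context} persist, and the bounds also hold for the $\rho$-derivatives. Let $U_\rho$ be generated by $G_\rho$, and $\hat U_\rho$ by $G_\rho+Z_\rho$. By uniqueness for linear differential equations, $\hat U_{\rho,N}(t)\Pi_N=U_N(t)\Pi_N$. Set
\[
A_\rho=\hat U_\rho^*H\hat U_\rho,\qquad H_\rho=U_\rho A_\rho U_\rho^*.
\]
For $N\geq N_1$, the family $A_\rho$ has ground state projection $\Pi_N$ and gap at least $\gamma$. The flow $\hat U_\rho U_\rho^*$ is generated by $U_\rho(1)U_\rho(t)^*Z_\rho(t)U_\rho(t)U_\rho(1)^*$. The bound \eqref{poly} is polynomial in the generator, so this family and its $\rho$-derivative are $O(\rho^{-\infty})$. Hence, in every norm,
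\begin{equation}\label{conv}
H_\rho-H=O(\rho^{-\infty}),\qquad\partial_\rho H_\rho=O(\rho^{-\infty}).
\end{equation}
It remains to replace $A_\rho$ and $U_\rho$ by objects of finite range. In the next two parts, $\rho$ varies in a compact set and estimates hold in every norm, with constants depending on both.

\emph{Part ii: Truncation of $A_\rho$.} Let $e\in\fg$ be the scalar family of vacuum expectations of $A_\rho$. Put $A^\circ_N=(A_\rho-e)_N$ for $N\geq N_1$, and $A^\circ_N=0$ otherwise. Then $A^\circ_N\Pi_N=0$, so $A^\circ(J)\Pi_J=0$ by \eqref{cells}. The remainder $A_\rho-A^\circ-e$ has finite range.

Let $0\leq\vartheta\leq1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define $A_{\rho,\varepsilon}$ from $A_\rho$ by multiplying each $A^\circ(J)$ by $\vartheta(\varepsilon^2|J|)$, multiplying the terms of $e$ of length $n$ by $\vartheta(\varepsilon^2n)$, and adding $\varepsilon\caN$. This family has finite range. By \eqref{rel}, the part removed from $A^\circ$ is bounded by $C\varepsilon^2\caN$. So for small $\varepsilon$ and $N\geq N_1$, the ground state projection is still exactly $\Pi_N$, and the gap is at least $\gamma$. Moreover,
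\begin{equation}\label{trunc}
A_{\rho,\varepsilon}-A_\rho=O(\varepsilon),\qquad\partial_\rho(A_{\rho,\varepsilon}-A_\rho)=O(\varepsilon),\qquad\partial_\varepsilon A_{\rho,\varepsilon}=O(1).
\end{equation}

\emph{Part iii: A smooth product formula.} Choose a countable basis $(C_i)$ of $\fs$ consisting of commuting families. Choose smooth $1$-periodic functions $\chi_i$ of mean $1$, supported in disjoint subintervals of each period. For a finite sum $F(t)=\sum_ic_i(t)C_i$, put
\[
F^\varepsilon(t)=\sum_ic_i(t)\chi_i(t/\varepsilon)C_i.
\]
Let $V(t)=V_{\rho,\varepsilon}(t)$ be generated by $G_\rho^\varepsilon$. It is a finite product of exponentials of commuting families, so it preserves finite range. The bound \eqref{poly} holds for $V$ uniformly in $\varepsilon$.

Integration by parts shows that $\int_0^t(\chi_i(u/\varepsilon)-1)Y(u)\,du=O(\varepsilon)$ whenever $Y$ and $Y'$ are $O(1)$. Apply this to
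\[
\partial_t\bigl(U_\rho^*VAV^*U_\rho\bigr)=iU_\rho^*[G_\rho^\varepsilon-G_\rho,VAV^*]U_\rho.
\]
It follows that conjugation by $V(t)$ and by $U_\rho(t)$, and likewise by their inverses, differ by $O(\varepsilon)$ on bounded subsets of $\fg$. For smooth $F$, a second application gives
\begin{equation}\label{aver}
\int_0^1V^*F^\varepsilon V\,dt=\int_0^1U_\rho^*FU_\rho\,dt+O(\varepsilon).
\end{equation}
For either parameter, $V(1)^*\partial V(1)=i\int_0^1V^*(\partial G_\rho^\varepsilon)V\,dt$. Taking $F=\partial_\rho G_\rho$ in \eqref{aver}, we find $V^*\partial_\rho V=U_\rho^*\partial_\rho U_\rho+O(\varepsilon)$ at $t=1$.

For the other derivative we use
\[
\varepsilon\partial_\varepsilon G_\rho^\varepsilon=-t\,\partial_t(G_\rho^\varepsilon)+t(\partial_tG_\rho)^\varepsilon,\qquad V^*\partial_t(G_\rho^\varepsilon)V=\partial_t(V^*G_\rho^\varepsilon V).
\]
Since $G_\rho(1)=0$, integration by parts and \eqref{aver} give
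\[
\varepsilon\int_0^1V^*(\partial_\varepsilon G_\rho^\varepsilon)V\,dt=\int_0^1V^*\bigl(\partial_t(tG_\rho)\bigr)^\varepsilon V\,dt=\int_0^1\partial_t\bigl(t\,U_\rho^*G_\rho U_\rho\bigr)dt+O(\varepsilon)=O(\varepsilon).
\]
Thus $V^*\partial_\varepsilon V=O(1)$ at $t=1$. Combining these estimates with \eqref{trunc}, the finite range family $H_{\rho,\varepsilon}=V(1)A_{\rho,\varepsilon}V(1)^*$ satisfies
\begin{equation}\label{final}
H_{\rho,\varepsilon}-H_\rho=O(\varepsilon),\qquad\partial_\rho(H_{\rho,\varepsilon}-H_\rho)=O(\varepsilon),\qquad\partial_\varepsilon H_{\rho,\varepsilon}=O(1).
\end{equation}

\emph{Part iv: Conclusion.} Given any positive continuous function of $\rho$, there is a smooth $\varepsilon(\rho)>0$ such that $\varepsilon$ and $|\varepsilon'|$ lie below it: integrate a sufficiently small positive function from $\rho$ to $\infty$. By \eqref{final}, we can therefore arrange that Part ii applies, and that $H_{\rho,\varepsilon(\rho)}-H_\rho$ and its total derivative are at most $e^{-\rho}$ in the norms with $k\leq\rho$. Put $s=1/\rho$. By \eqref{conv}, the curve $s\mapsto H_{\rho,\varepsilon(\rho)}$ extends to a continuously differentiable curve on $[0,1/R_0]$, with value $H$ and derivative zero at $s=0$. Its range is locally bounded for $s>0$, and its gap is at least $\gamma$ for $N\geq N_1$.

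From $\rho=R_0$ we continue along $V(t)A_{\rho,\varepsilon}V(t)^*$, with $t$ decreasing from $1$ to $0$. Finally, we interpolate linearly from $A_{\rho,\varepsilon}$ to $\caN$. A convex combination of Hamiltonians with the same ground state projection has at least the smaller of their gaps. The pieces are joined with vanishing derivatives.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The first statement is contained in Proposition~\ref{normal}. Proposition~\ref{exact}, applied to both models, shows that (i) implies (ii). Given (ii), the spectral flow has a continuous generator in $\fg$ and conjugates $P^0_N$ to $P^1_N$. All ground states on the infinite chains are limits of finite volume ones, so the limiting automorphisms give (iii). An automorphism induces an affine isomorphism of state spaces, so (iii) implies (i).

Now prescribe $N_0$. Along a continuous path with a uniform gap, the multiplicity $d_N$ is constant, so the conditions are necessary. Conversely, take a path that is exact from $N_1$ on. For each $N_0\leq N<N_1$, replace $H_N(s)$ by a smooth path of matrices from $H_N^0$ to $H^1_N$ with constant ground state multiplicity. Such a path is obtained by interpolating the ordered eigenvalues linearly and connecting the eigenbases in the unitary group. By \eqref{diff}, only terms of length at most $N_1+1$ change.
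\end{proof}

\section{Paths of bounded range}\label{sec:bounded}

It suffices to join each end point to the standard family by a path of bounded range that is exact for large $N$. The short chains are then treated as above.

\begin{lemma}\label{one}
A model with $l=r=1$ is joined to $\caN$ by such a path.
\end{lemma}
\begin{proof}
Let $U$ be the flow of Proposition~\ref{normal}, and let $\caT_R$ delete the terms of length greater than $R$. Consider
\[
(1-s)H+s\,\caT_R(U\caN U^*),\qquad0\leq s\leq1.
\]
Conjugate by $U^*$ and subtract $(1-s)E_N$. For large $N$ the result is $K+V$, with
\[
K=(1-s)(U^*HU-E_N)+s\caN\geq\min\{\gamma,\tfrac12\}(1-\Pi^0)+\tfrac s2\caN,\qquad K\Pi^0=0,
\]
and $\tn V_k\leq s\,O(R^{-\infty})$. Lemma~\ref{stab} applies for all $s>0$ with one large $R$. We continue along $\caT_R(U(t)\caN U(t)^*)$ from $t=1$ to $t=0$. The same lemma applies there with $K=\caN$.
\end{proof}

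\subsection{Frustration-free models}

\begin{proof}[Proof of Theorem~\ref{bounded}]
Let $H$ be frustration free, of range $R$. We reduce the problem to Lemma~\ref{one} by decoupling the edge states.

\emph{Part i: An algebraic set of boundary conditions.} For large $k$, let $\iota_k:\bbC^l\otimes\bbC^r\to\caH_k$ be the isometry onto $\ker H_k$ given by $U_k$ on $\Ran\Pi_k\cong\bbC^l\otimes\bbC^r$. For $n\geq R$, compress $H_{n+2k}$ by $\iota_k$ on its first and last $k$ sites. The result has the form
\[
h_n(b)=b^L+H_n+b^R\qquad\text{on}\quad(\bbC^l\otimes\bbC^r)\otimes\caH_n\otimes(\bbC^l\otimes\bbC^r).
\]
Here $b^L$ couples the left factor to the first $R$ sites of $\caH_n$, and $b^R$ is the analogous term on the right. The pair $b=b_k=(b_k^L,b_k^R)$ does not depend on $n$, and it lies in a finite dimensional real vector space that does not depend on $k$.

By frustration-freeness, the subspace to which we compressed contains $\ker H_{n+2k}$. So $h_n(b_k)$ has a kernel of dimension $lr$, and its other eigenvalues are at least $\gamma$. The operator $U_k^*(\cdot)U_k$ maps an observable at one end of the block to one that is quasi-local at that end and converges as $k\to\infty$. Therefore
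\[
b_k\longrightarrow b_\infty=(1_l\otimes b',\ b''\otimes1_r),
\]
and the limit does not act on the two outermost factors. By continuity, every $h_n(b_\infty)$ has the same two spectral properties. The set
\[
\caZ=\{b:\ \dim\ker h_n(b)\geq lr\ \text{ for all }n\geq R\}
\]
is defined by the vanishing of minors. By Hilbert's basis theorem it is a real algebraic set. By the local conic structure of such sets \cite[Theorem 9.3.6]{BCR}, every point of $\caZ$ close to $b_\infty$ is joined to it by a continuous semialgebraic path that stays in $\caZ$ and close to $b_\infty$. Such a path has Puiseux expansions at its finitely many singular points, so it is continuously differentiable after reparametrization.

Fix an even $k\geq2a$ so large that $b_k$ is joined to $b_\infty$ within the set $\|b^L-b_\infty^L\|+\|b^R-b_\infty^R\|\leq\gamma/4$. Along this path, $h_n(b)$ has exactly $lr$ eigenvalues below $3\gamma/4$. Since $b\in\caZ$, all of them are zero.

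\emph{Part ii: Back to the chain.} For an isometry $\iota:\bbC^l\otimes\bbC^r\to\caH_k$ and $N=n+2k$, let
\[
\hat H_N(b,\iota)=\lambda(1-\iota\iota^*)_{[1,k]}+\iota b^L\iota^*+1\otimes H_n\otimes1+\iota b^R\iota^*+\lambda(1-\iota\iota^*)_{[N-k+1,N]},
\]
with $\lambda\geq1+\|b^L\|+\|b^R\|$ along the path. Set $\hat H_N=0$ for $n<R$. This is a family of bounded range. It commutes with the two end projections $\iota\iota^*$. It is unitarily equivalent to $h_n(b)$ where both equal $1$, and it is at least $1$ elsewhere.

The families $H$ and $\hat H(b_k,\iota_k)$ have the same ground states, so we may interpolate linearly between them. We then move $b_k$ to $b_\infty$. Next we move $\iota_k$ through isometries to $\iota'\otimes\iota''$, where $\iota':\bbC^l\to\caH_{k/2}$ has range $\Ran(Q_L\otimes\Pi^0)$ and $\iota'':\bbC^r\to\caH_{k/2}$ has range $\Ran(\Pi^0\otimes Q_R)$. The resulting family has the same ground states as
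\begin{equation}\label{split}
(1-\iota'\iota'^*)_{[1,k/2]}+1\otimes H'_{N-k}\otimes1+(1-\iota''\iota''^*)_{[N-k/2+1,N]},
\end{equation}
where
\[
H'_{n+k}=\lambda(1-\iota''\iota''^*)+\iota''b'\iota''^*+1\otimes H_n\otimes1+\iota'b''\iota'^*+\lambda(1-\iota'\iota'^*).
\]
We interpolate linearly to \eqref{split}. For large $N$, the family $H'$ has a simple zero eigenvalue and a uniform gap. It differs from a padded copy of $H$ by boundary families, so it has the same dynamics on $\bbZ$. Hence it is a model, with $l=r=1$.

Inserting the path of Lemma~\ref{one} for $H'$ in \eqref{split} leads to a family with ground state projection $\Pi_N$. A last linear interpolation ends at $\caN$.
\end{proof}

\subsection{The $SO(2J+1)$ models}

\begin{proof}[Proof of Corollary~\ref{SO}]
Both chains have $d=2J+1$ and are frustration free. By \cite[Section 2]{BN}, the PVBS chain is gapped, has a unique zero energy state on $\bbZ$, and has $l=r=2^J$. Its ground states on $N$ sites are labelled by the sets of at most $N$ out of $2J$ particle types.

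By \cite[Section 4]{BN}, the ground states of the $SO(2J+1)$ chain are the matrix product states of the Clifford generators in dimension $2^J$, whose transfer operator is primitive. By \cite{FNW}, this chain is gapped and has a unique zero energy state as well. The products of $N$ generators span the monomials of degree $j\leq N$ with $j\equiv N$ modulo $2$, and monomials of one parity are linearly independent. Hence
\[
d_N=\sum_{j\leq N,\ j\equiv N}\binom{2J+1}{j}=\sum_{j\leq N}\binom{2J}{j},
\]
which is the PVBS value for every $N\geq1$. By Remark~\ref{FFunique}, both chains are models. For the $SO(2J+1)$ chain we have $lr=4^J$, and $l=r$ by reflection symmetry. Theorems~\ref{main} and~\ref{bounded} now apply with $N_0=1$.
\end{proof}

\end{document}
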